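\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[A Brjuno condition for condensation in weak turbulence]{A Brjuno Condition for Finite Time Condensation in the Weak Turbulence Equation for the Nonlinear Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which initial data form a condensate in finite time under the isotropic kinetic equation associated with the cubic Schr\"odinger equation in three dimensions. Let $E(r)$ be the distance from the initial measure to the arithmetic progressions of step at least $r$, and assume that the measure has an exponential moment. If $\int_0^1\log E(r)\,dr>-\infty$, every weak solution condenses in finite time. If the integral diverges, then for almost every translate of the datum no weak solution does. Every finite datum not carried by a set of logarithmic capacity zero condenses, and $\delta_1+\delta_{1+\alpha}+\delta_2$ condenses if and only if $\alpha$ is a Brjuno number. We also prove that every solution which reaches the origin only in infinite time pulsates. This answers a question of Escobedo and Vel\'azquez.
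\end{abstract}
\maketitle

\section{Introduction}

Weak turbulence theory replaces a weakly nonlinear wave equation with random phases by a kinetic equation for the distribution of wave action among the Fourier modes. For the cubic Schr\"odinger equation in $\R^3$ and isotropic spectra, this distribution is a nonnegative measure $g_t$ in the frequency $\omega=|k|^2$. It satisfies (cf.\ \cite{DNPZ}, \cite{EV})
\begin{equation}\label{eq}
\frac{d}{dt}\int\varphi\,dg_t=\iiint\frac{\Phi\,[\varphi(\omega_3)+\varphi(\omega_4)-\varphi(\omega_1)-\varphi(\omega_2)]}{\sqrt{\omega_1\omega_2\omega_3}}\,dg_t^{\otimes3},
\end{equation}
where $\omega_4=\omega_1+\omega_2-\omega_3$ and $\Phi=\min_j\sqrt{(\omega_j)_+}$. We say that a solution \emph{condenses} if $g_T(\{0\})>0$ for some $T<\infty$.

Escobedo and Vel\'azquez \cite{EV} constructed global solutions of finite mass and proved that they converge to a Dirac mass. The limit lies at the origin unless $g_0$ is carried by a progression $b+h\N_0$ with $h\ge b>0$. When the limit is at the origin, they obtained an alternative: either the solution condenses, or it is close, at most times, to a Dirac mass at a positive frequency which tends to zero. They gave examples of both cases. Their examples of the second case pulsate: the Dirac mass breaks up and forms again infinitely often. They asked whether this is always so.

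Our aim is to decide from $g_0$ which alternative holds. For a finite measure $g\ge0$ on $[0,\infty)$ and $r>0$, set
\begin{align*}
E_g(r)&=\inf_{h\ge r,\ b\in\R}\int\min\{1,\dist(\omega,b+h\Z)\}\,dg,\\
E_g^+(r)&=\inf_{h\ge b\ge r}\int\min\{1,\dist(\omega,b+h\N_0)\}\,dg.
\end{align*}
Both are nondecreasing in $r$ and in $g$. We call $g$ a \emph{Brjuno measure} if
\begin{equation}\label{B}
\int_0^1\log E_g(r)\,dr>-\infty .
\end{equation}
This property is invariant under translations and dilations. By H\"older's inequality, whether $e^{-\lambda\omega}g$ is a Brjuno measure does not depend on $\lambda>0$, and $\lambda=0$ may be included if $g$ has an exponential moment.

\subsection{Main results}
The results hold for all weak solutions, and uniqueness is never used.

\textbf{1.} If $e^{-\omega}g_0$ is a Brjuno measure, or if $\int_0^1\log g_0([0,r])\,dr>-\infty$, then every solution condenses (cf.\ Theorem \ref{suff}).

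\textbf{2.} If some solution condenses, then $\int_0^1\log E^+_{g_0}(r)\,dr>-\infty$ (cf.\ Theorem \ref{nec}).

\textbf{3.} For data with an exponential moment, \eqref{B} is the optimal translation invariant condition. If it holds, all translates of $g_0$ condense. If it fails, almost no translate does (cf.\ Theorem \ref{main}). The words ``almost no'' cannot be replaced by ``no'' (cf.\ Remark \ref{exc}).

\textbf{4.} Every datum not carried by a set of logarithmic capacity zero condenses. The datum $\delta_1+\delta_{1+\alpha}+\delta_2$ condenses exactly when $\alpha$ is a Brjuno number. There is also an exact criterion for the dyadic data of \cite{EV}, and there are nonatomic data which never condense (cf.\ Corollary \ref{cor}).

\textbf{5.} Every solution which tends to the origin without condensing pulsates (cf.\ Theorem \ref{puls}).

The mechanism is the following. A Dirac mass at $\omega=a$ is unstable, with growth rate of order $1/a$. If $g_0$ is at distance $e^{-L}$ from a progression whose step and first point are of order $a$, the solution waits near $\delta_a$ for a time of order $aL$. Summing these times over the scales gives \eqref{B}.

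\subsection{Relation with earlier work}
Condensation for the related Nordheim equation was proved by Lu \cite{Lu} and by Escobedo and Vel\'azquez \cite{EV1}, \cite{EV2}; see also Luo and Liu \cite{LL1}. For \eqref{eq}, the sufficient condition in \cite{EV} is a bound $g_0([0,r])\ge cr^{3/2}$ for small $r$, together with a concentration hypothesis near the origin. Staffilani and Tran \cite{ST} allow any power of $r$, again with a concentration hypothesis, and treat more general dispersion laws. Luo and Liu \cite{LL2} consider \eqref{eq} with an extra factor $(\omega_1\omega_2\omega_3\omega_4)^\nu$. For $0<\nu<1/4$ they prove that the solutions they construct condense whenever $g_0$ has an absolutely continuous part. We know of no earlier criterion of arithmetic type, and of no earlier necessary condition of comparable strength to a sufficient one.

The symmetrized equation and its monotonicity come from \cite{Lu}, \cite{EV1}, \cite{EV}. Lemmas \ref{diss} and \ref{bad} are variants of estimates in \cite{EV} and \cite{ST}. Theorem \ref{nec} is a quantitative form of the invariance of progressions found in \cite{EV}. The arithmetic condition is that of Brjuno \cite{Br} in small divisor theory, where its optimality is due to Yoccoz \cite{Yo}. Part (i) of Lemma \ref{circle} adapts the classical bound on the diameter of a graph in terms of its minimum degree (cf.\ \cite{EPPT}).

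\subsection{Plan of the paper}
Section 2 contains the basic estimates. Section 3 proves the sufficient conditions. Section 4 treats solutions without condensation. Section 5 contains the criterion, examples and open problems. Section 6 proves a combinatorial lemma used in Section 3.

\section{Weak solutions and basic estimates}

\subsection{Weak solutions}
\begin{definition}
A weak solution is a narrowly continuous family $(g_t)_{t\ge0}$ of nonnegative measures on $[0,\infty)$, with constant, finite, positive mass, which satisfies \eqref{eq} for all $\varphi\in C_c^2([0,\infty))$. The integrand is extended by continuity to $[0,\infty)^3$.
\end{definition}

These are the solutions with interacting condensate of \cite{EV}. They are shown there to exist if $g_0([R,\infty))=O(R^{-\alpha})$ for some $\alpha>0$. After rescaling time we may assume that the mass is one. The image of $g_{at}$ under $\omega\mapsto\omega/a$ is again a solution.

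We write $\av{\varphi}_t=\int\varphi\,dg_t$ and $B(p,r)=[p-r,p+r]$. Constants $c,C>0$ may change from line to line. They are absolute in Sections 2 and 4 and may depend on $g_0$ elsewhere.

Let $x\le y\le z$ be the increasing rearrangement of $(\omega_1,\omega_2,\omega_3)$. Symmetrization gives $\frac d{dt}\av{\varphi}_t=\iiint G_\varphi\,dg_t^{\otimes3}$, where
\begin{equation}\label{G}
\begin{split}
3\sqrt{yz}\,G_\varphi={}&[\varphi(z+y-x)+\varphi(z-y+x)-2\varphi(z)]\\
&+\beta\,[\varphi(z)+\varphi(x+y-z)-\varphi(x)-\varphi(y)]
\end{split}
\end{equation}
and $\beta=((x+y-z)_+/x)^{1/2}\in[0,1]$. We put $\beta=0$ if $x=0$, and $G_\varphi=0$ if $y=0$. By Taylor's formula,
\begin{equation}\label{Gb}
\sqrt{yz}\,|G_\varphi|\le C\min\{\|\varphi\|_\infty,\ \|\varphi''\|_\infty y^2,\ \|\varphi''\|_\infty(z-x)^2\}.
\end{equation}
In particular $|G_\varphi|\le C(\|\varphi\|_\infty\|\varphi''\|_\infty)^{1/2}$, and $G_\varphi$ is continuous. By truncation the equation holds for all $\varphi\in C_b^2$, and $\av\varphi_t$ is $C^1$. Both brackets in \eqref{G} are nonnegative for convex $\varphi$. Hence
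\begin{equation}\label{mono}
\av{(1-\omega/r)_+}_t\quad\text{is nondecreasing in $t$, for every $r>0$.}
\end{equation}

\subsection{Concentration near a Dirac mass}
\begin{lemma}\label{diss}
Let $v_\rho(t)=\rho^{-2}\iint_{x\le y\le\rho}(y-x)^2dg_t\,dg_t$. Then $\int_0^\infty v_\rho^2\,dt\le C\rho$. In particular $\int_Jv_\rho\,dt\le C(\rho|J|)^{1/2}$ for every interval $J$.
\end{lemma}
\begin{proof}
Take $\varphi=e^{-\omega/\rho}$. Then $G_\varphi\ge0$, and $G_\varphi\ge c\rho^{-3}(y-x)^2$ if $z\le\rho$. The function $f(y)=\rho^{-2}\int(y-x)_+^2dg_t(x)$ is at most $1$ on $[0,\rho]$. Therefore
\[
\frac d{dt}\av\varphi_t\ge\frac c\rho\iint_{y\le z\le\rho}f(y)f(z)\,dg_t\,dg_t\ge\frac c{2\rho}v_\rho^2 .
\]
Integrate in time.
\end{proof}
We will combine this with the elementary bound
\begin{equation}\label{shell}
g_t([\rho,2\rho])\le Cv_{2\rho}(t)\qquad\text{if }g_t([0,4\rho/5])\ge1/5 .
\end{equation}

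Suppose that $g$ does not condense. Then the identity
\begin{equation}\label{Om}
\av{(1-\omega/(2\Omega(t)))_+}_t=1/2
\end{equation}
defines a positive continuous function $\Omega$, which is nonincreasing by \eqref{mono}. We have $g_t([0,2\Omega(t)])\ge1/2$, so \eqref{shell} applies for $\rho\ge4\Omega(t)$. Given a small $\eta>0$, call a time $t$ \emph{good} if $g_t(B(\Omega(t),\eta\Omega(t)))\ge1-\eta$, and \emph{bad} otherwise.

\begin{lemma}\label{bad}
The set of bad times has finite measure.
\end{lemma}
\begin{proof}
Let $\sigma>0$ be small. By \eqref{mono} there is a dyadic $R\ge8\Omega(0)$ with $g_t((R,\infty))\le\sigma$ for all $t$. By Lemma \ref{diss}, the times at which $v_\rho>\sigma(\rho/R)^{1/4}$ for some dyadic $\rho\le R$ have measure at most $C\sigma^{-2}\sum_\rho(R\rho)^{1/2}<\infty$.

At any other time, take a dyadic $\rho_0\in[4\Omega,8\Omega)$. By \eqref{shell}, $g_t((\rho_0,\infty))\le C\sigma$. Since $v_{\rho_0}\le\sigma$, Chebyshev's inequality gives $p$ with $g_t(B(p,\sigma^{1/4}\rho_0))\ge1-C\sigma^{1/2}$. Now \eqref{Om} forces $|p-\Omega|\le C\sigma^{1/4}\Omega$. So the time is good if $\sigma$ is small enough.
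\end{proof}

\subsection{Instability of the Dirac masses}
Fix a smooth nonincreasing $\chi$ equal to $1$ on $[0,3/2]$ and to $0$ on $[7/4,\infty)$. Given $a>0$, set
\[
\psi_p(\omega)=\chi(\omega)(\omega-p)^2,\qquad V(t)=\min_{0.9\le p\le1.1}\int\psi_p(\omega/a)\,dg_t .
\]
\begin{lemma}\label{inst}
The function $V$ is Lipschitz, and for a.e.\ $t$,
\begin{equation}\label{V1}
V'\ge-\frac CaV+\frac c{a^2}\,g_t([0.8a,1.2a])\iint_{2a\le y\le z\le y+a/4}\frac{(z-y)^2}{\sqrt{yz}}\,dg_t\,dg_t .
\end{equation}
If $\eta$ is below an absolute constant, then at good times with $0.95a\le\Omega(t)\le a$ we have $V\le C\eta$ and, almost everywhere, $V'\ge cV/a$.
\end{lemma}
\begin{proof}
By scaling we take $a=1$. At a point of differentiability, $V'=\iiint G_\psi\,dg_t^{\otimes3}$, where $\psi=\psi_p$ and $p$ is a minimizer. Put $\Sigma=\psi(x)+\psi(y)+\psi(z)$. If $y<1/4$, then $\Sigma\ge c$ and $|G_\psi|\le C$. Together with \eqref{G} this gives
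\begin{equation}\label{Gpsi}
G_\psi\ge-C\Sigma+\mathbf 1_{\{y\ge1/4\}}\frac{\psi(x+z-y)+\beta\psi(x+y-z)}{3\sqrt{yz}} .
\end{equation}
For $x\le1.2$ and $z-y\le1/4$ we have $\psi(x+z-y)\ge(z-y)^2/2-\psi(x)$. This proves \eqref{V1}.

Let $t$ be good and $0.95\le\Omega\le1$. Put $l(\omega)=\chi(\omega)(\omega-p)$ and $e(\omega)=\min\{1,|\omega-p|\}$. The minimizer is interior, so $\av l_t=0$ and $p=\Omega+O(\eta)$. Hence $V+\av e_t\le C\eta$. We claim that
\begin{equation}\label{pt}
G_\psi\ge c\Sigma-\frac2{3p}\sum_{i<j}l(\omega_i)l(\omega_j)-C\sum_{i\ne j}\psi(\omega_i)e(\omega_j).
\end{equation}
Integrating \eqref{pt} gives $V'\ge(3c-C\eta)V$, which is the assertion. To prove \eqref{pt}, call a variable near if $e\le\sigma$ and far otherwise, where $\sigma\le1/100$ is a small absolute constant.

If all three variables are near, $\psi$ is quadratic at all the arguments in \eqref{G}. Then $G_\psi=\frac2{3p}(\Sigma-\sum_{i<j}l(\omega_i)l(\omega_j))+O(\sigma\Sigma)$.

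If at least two are far, the last sum in \eqref{pt} is at least $\sigma\Sigma$. The claim follows from \eqref{Gpsi} and $l^2\le\psi$.

Suppose that exactly one variable $u$ is far, and let $\Sigma'=\Sigma-\psi(u)$. The last sum is at least $\sigma\Sigma'$. By Young's inequality it suffices to show that $G_\psi\ge c\psi(u)-C\Sigma'$. If $u=z$, the first bracket in \eqref{G} is at least $-C(y-x)^2\ge-C\Sigma'$. The second is at least $\psi(z)-\Sigma'$, and $\beta\ge c$ whenever $\psi(z)\neq0$. If $u=x$, use $\psi(x+z-y)\ge\psi(x)/2-2\Sigma'$ and, when $\beta>0$, $\psi(x+y-z)\ge\psi(x)$.
\end{proof}

We fix such an $\eta\le1/100$. An interval $[t_0,t_0+\theta]$ is a \emph{plateau at level $a$} if $0.95a\le\Omega\le a$ on it and its bad times have measure at most $c_0\theta$. If the absolute constant $c_0$ is small, Lemma \ref{inst} and the bound $V\le C$ give, on a plateau,
\begin{equation}\label{plat}
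V(t)\le Ce^{-c\theta/a}\qquad\text{for }t_0\le t\le t_0+\theta/2 .
\end{equation}

\subsection{Lower bounds away from the origin}
Let $\Theta(s)=\cos^4(\pi s/2)$ for $|s|\le1$, and $\Theta(s)=0$ otherwise. For $0<r\le1/2$, put $\phi_r(t,p)=\int\Theta((\omega-p)/r)\,dg_t$ and
\[
\lambda_r(t)=1+\iint_{x\le y<1/4}\min\Big\{1,\frac{(y-x)^2}{r^2}\Big\}\frac{dg_t\,dg_t}{\sqrt y}\le Cr^{-1/2}.
\]
Note that $\lambda_r$ is nonincreasing in $r$. Let $\Pi^r_t$ be the image of $y^{-1/2}dg_t(x)dg_t(y)$, restricted to $\{x+r\le y<1/4\}$, under $(x,y)\mapsto y-x$. Let $Q_X=[1/4,X]^2\times[0,X]$.

\begin{lemma}\label{low}
For $1\le p\le X$,
\begin{equation}\label{phi}
\partial_t\phi_r\ge-C\lambda_r\phi_r+cX^{-3/2}\Big[(\phi_r*\Pi_t^r)(p)+\iiint_{Q_X}\Theta\Big(\frac{\omega_4-p}r\Big)dg_t^{\otimes3}\Big].
\end{equation}
Consequently, for $s\le t$ and $L=\int_s^t\lambda_r$, the following hold.

(a) $g_t(B(p,r))\ge\frac14e^{-CL}g_s(B(p,r/2))$ for $p\ge1$.

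(b) Let $\Pi=\int_s^t\Pi^r_{t'}\,dt'$ and $\mathcal E=\sum_{k\ge0}(c_X\Pi)^{*k}/k!$, with $c_X=cX^{-3/2}$. For Borel sets $A\subset[0,X]$,
\[
g_t(A+B(0,2r))\ge e^{-CL}\big(g_s|_{[2,\infty)}*\mathcal E\big)(A).
\]

(c) Let $r\le1/12$, and let $p_1,p_2,p_3$ and $p=p_1+p_2-p_3$ lie in $[1,X]$. If $g_{t'}(B(p_i,r))\ge m_i$ for $s\le t'\le t$, then
\[
g_t(B(p,6r))\ge cX^{-3/2}(t-s)e^{-CL}m_1m_2m_3 .
\]
\end{lemma}
\begin{proof}
Since $\Theta''\ge-\pi^2\Theta$, variation of constants gives $\Theta(s+u)+\Theta(s-u)\ge2\Theta(s)\cos\pi u$ for $|u|\le1$. Let $\varphi=\Theta((\cdot-p)/r)$, which vanishes on $[0,1/2]$.

If $y<1/4$, the term with $\beta$ in \eqref{G} vanishes. With $u=y-x$, the first bracket is at least $\mathbf 1_{\{u\ge r\}}\varphi(z+u)-\pi^2\min\{1,u^2/r^2\}\varphi(z)$. Here $\varphi(z)\ne0$ implies $z\ge1/2$. For $u\ge r$, $\varphi(z+u)\neq0$ implies $1/4\le z\le X$.

If $y\ge1/4$, the negative terms in $G_\varphi$ are bounded by $C(\varphi(x)+\varphi(y)+\varphi(z))$. On $Q_X$ one of the positive terms is $\varphi(\omega_4)$, and its coefficient is at least $cX^{-3/2}$ whenever $\varphi(\omega_4)\ne0$. This proves \eqref{phi}.

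Since $\Theta\ge1/4$ on $[-1/2,1/2]$, (a) and (c) follow by integration in time. For (b), the jumps $u$ are positive, so iterating Duhamel's formula gives $\phi_r(t,\cdot)\ge e^{-CL}(\mathbf 1_{[1,\infty)}\phi_r(s,\cdot))*\mathcal E$ on $(-\infty,X+1]$. Integrate this over $p\in A+B(0,r)$.
\end{proof}

\section{Finite time condensation}

\begin{theorem}\label{suff}
Let $g_0$ be a finite nonnegative measure. Suppose that $e^{-\omega}g_0$ is a Brjuno measure, or that $\int_0^1\log g_0([0,r])\,dr>-\infty$. Then every weak solution with datum $g_0$ condenses.
\end{theorem}

Throughout this section $g$ is a solution which does not condense, and $g_0$ is not a Dirac mass. After a dilation, the support of $g_0$ contains $4$ and $4+d_0$, for some $d_0>0$. We fix
\[
H=100(1+d_0+\Omega(0)),\qquad K_k=[kH,(k+1)H),\qquad I=[H,8H).
\]
We will show that a long plateau forces $g_t|_I$, and therefore $g_0$, to be very close to a progression.

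\subsection{Transfer of information to the initial datum}
\begin{lemma}\label{cells}
Let $K_k'$ be the middle third of $K_k$. Then $g_t(K_k')\ge e^{-C(k+1)}$ for $1\le t\le2$ and $k\ge0$. Moreover, $g_t(K'_2),\,g_t(K'_4)\ge e^{-Ct}$ for $t\ge2$.
\end{lemma}
\begin{proof}
Let $r_0=\min\{1,d_0\}/100$. Say that $p$ has weight $m$ after time $s$ if $g_t(B(p,r_0))\ge m$ for $s\le t\le2$. By Lemma \ref{low}(a), the points $4$ and $4+d_0$ have weight $c$ after time $0$.

Let $p_1,p_2,p_3\in[1,X]$ have weights $m_i$ after time $s$, and let $p=p_1+p_2-p_3\in[2,X]$. Apply Lemma \ref{low}(c) at time $s+\sigma$, select a ball of radius $r_0/2$ by pigeonholing, and apply (a). We find a point within $6r_0$ of $p$ which has weight $cX^{-3/2}\sigma m_1m_2m_3$ after time $s+\sigma$. In particular, we can move a point by $\pm d_0$, up to an error $6r_0$, losing a factor $cX^{-3/2}\sigma$.

We claim that every $x\in[H/2,2^jH]$ is within $d_0$ of a point which has weight $\mu_j$ after time $1-2^{-j-1}$, where $\mu_0>0$ and $\mu_{j+1}=C^{-j-1}\mu_j^2$. For $j=0$, a bounded number of moves suffices. For $x\in(2^jH,2^{j+1}H]$, take the point $p$ near $x/2$, form $p+p-4$, and make a bounded number of moves. The recursion gives $\mu_j\ge e^{-C2^j}$, which proves the first assertion. The second follows from Lemma \ref{low}(a).
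\end{proof}

\begin{lemma}\label{back}
Let $\Lambda=b+h\Z$ with $h\le1$, and let $d=\dist(\cdot,\Lambda)$. There is $C_1$ such that, if $t\ge2$, $Y\ge C_1th^{-1/2}$ and $\int_Id\,dg_t\le e^{-Y}$, then $\int e^{-\omega}d\,dg_0\le e^{-cY}$.
\end{lemma}
\begin{proof}
Let $X=c_1Y$, with $c_1$ small. Let $J\subset[1,X]$ be an interval with endpoints in $\Lambda$. The function $\Psi_J=\mathbf 1_J\sin^4(\pi(\omega-b)/h)$ is a sum of translates of $\Theta(2\omega/h)$, and $(2d/h)^4\le\Psi_J\le\pi d/h$ on $J$. Summing \eqref{phi}, we get for $s\le s'$
\begin{equation}\label{PsiJ}
\av{\Psi_J}_s+cX^{-3/2}\int_s^{s'}\iiint_{Q_X}\Psi_J(\omega_4)\,dg_{t'}^{\otimes3}dt'\le e^{Cs'h^{-1/2}}\av{\Psi_J}_{s'} .
\end{equation}
Take $[2H,7H]\subset J\subset I$ and $s'=t$. If $C_1$ is large, H\"older's inequality gives a time $s_0\in[1,2]$ with
\[
\int_{K_4}d\,dg_{s_0}+\iiint_{Q_X}(\mathbf 1_{[2H,7H]}d)(\omega_4)\,dg_{s_0}^{\otimes3}\le e^{-Y/5}.
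\]
Let $e_k$ be the average of $d$ on $K_k$ with respect to $g_{s_0}$. If $k\ge1$ and $(\omega_1,\omega_2,\omega_3)\in K_4\times K_k\times K_{k\pm1}$, then $\omega_4\in[2H,7H]$. Also
\begin{equation}\label{sub}
d(\omega_3)\le d(\omega_1)+d(\omega_2)+d(\omega_4).
\end{equation}
By Lemma \ref{cells}, $e_{k\pm1}\le e_k+e_4+e^{CX-Y/5}$ as long as these intervals lie in $[0,X]$. For small $c_1$ we conclude that $\int_{[0,X-H]}d\,dg_{s_0}\le e^{-Y/6}$.

Now use \eqref{PsiJ} with $[2,X-2H]\subset J\subset[1,X-H]$ and $s'=s_0$. It gives $\int_{[2,X-2H]}d\,dg_s\le e^{-cY}$ for $0\le s\le1$, and a similar bound for the triple integral. In the latter, take $\omega_1,\omega_2\in B(4,r_0)$ and $\omega_3\in[0,4]$. By \eqref{sub},
\[
\int_0^1\int_{[0,4]}d\,dg_s\,ds\le e^{-cY}.
\]
By \eqref{Gb}, the mean of $\chi(\omega/2)\sin^2(\pi(\omega-b)/h)$ is Lipschitz in time with constant $C/h$. Its integral over $[0,1]$ is at most $e^{-cY}$, so its initial value is at most $e^{-cY}$, with a smaller $c$. This controls $\int_{[0,2]}d\,dg_0$. Finally, the region $\omega>X-2H$ contributes at most $e^{2H-X}$.
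\end{proof}

\subsection{Spreading of the mass in $I$}
Lemmas \ref{low}(b) and \ref{cells} have the following consequence. Let $2\le s\le t$, and let $\nu\le\mathcal E$ be a measure on $[0,1]$, where $X=9H$. For every closed set $A$,
\begin{equation}\label{spread}
g_t(I\setminus A)\ge e^{-C(s+L)}\inf_{z\in\R}\nu(\{u:\dist(z+u,A)>2r\}).
\end{equation}
We apply it to the jumps produced by the energy which the Dirac mass releases as it moves down.

\begin{lemma}\label{energy}
There is $w_0\in(0,1/2)$ with the following property. Let $t_-\ge2$ be a good time with $w=\Omega(t_-)\le w_0$. Suppose that $\Omega(t_0)\le w/32$ and $t_1\ge t_0+w^{1/2}$. Then $g_{t_1}(I\setminus A)\ge\exp(-Ct_1\log^2w)$ in each of the following cases:

(i) $A$ is a union of at most $w^{-1/60}$ closed intervals of length at most $w$;

(ii) $A=\Lambda+B(0,3w)$, where $\Lambda$ is a progression of step at least $1000w$.
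\end{lemma}
\begin{proof}
Let $100w\le\rho\le w^{7/8}$ and $\varphi=\omega\chi(\omega/\rho)$. Then $|G_\varphi|\le C$. We claim that $G_\varphi\ge0$ if none of $x,y,z$ lies in $[\rho/2,2\rho]$. If $z<\rho/2$, then $G_\varphi=0$. If $z>2\rho$, a negative term can occur only if $\beta>0$, $y>2\rho$ and $x<\rho/2$. That term is $-\beta x$, and it is compensated by $\varphi(x+z-y)=x+z-y$. Hence
\[
\frac d{dt}\av\varphi_t\ge-Cg_t([\rho/2,2\rho]).
\]
We have $\av\varphi_{t_-}\ge0.9w$. By \eqref{shell} and Lemma \ref{diss}, applied to the dyadic shells above $4\Omega(t_0)$, the average of $\av\varphi_t$ over $[t_0,t_0+w^{1/2}]$ is at most $w/8+C\rho^{3/2}w^{-1/4}\le w/2$. Therefore
\begin{equation}\label{visit}
\int_{t_-}^{t_1}g_t([\rho/2,2\rho])\,dt\ge cw .
\end{equation}

We use \eqref{spread} on $[t_-,t_1]$ with $r=4w$. Splitting $y$ dyadically,
\[
\lambda_r\le1+C\sum_{\rho'\le r}\rho'^{\,3/2}r^{-2}v_{\rho'}+C\sum_{r\le\rho'\le1/4}\rho'^{\,-1/2}v_{2\rho'},\qquad\rho'\in r2^{\Z}.
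\]
So $L\le Ct_1|\log w|$ by Lemma \ref{diss}.

Let $\rho_i=100^iw$ for $1\le i\le n=\lfloor\frac18\log_{100}(1/w)\rfloor$. Since $g_t([0,2w])\ge1/2$, \eqref{visit} gives $\Pi([\rho_i/4,2\rho_i])\ge cw$. Let $\pi_i$ be the normalized restriction of $\Pi$ to this interval. Then
\[
\mathcal E\ge\nu:=(cw)^n(\delta_0+\pi_1)*\dots*(\delta_0+\pi_n).
\]
For any $u_i\in[\rho_i/4,2\rho_i]$, the $2^n$ subset sums of the $u_i$ are more than $20w$ apart. An interval of length $17w$ thus carries at most a fraction $2^{-n}$ of $\nu$. Since $w^{-1/60}\le2^{n-1}$ for small $w$, (i) follows. For (ii), note that if $25w\le u\le200w$, then one of $z$, $z+u$ is at distance more than $11w$ from $\Lambda$. Apply \eqref{spread} with $cw(\delta_0+\pi_1)$ in place of $\nu$.
\end{proof}

\subsection{The length of a plateau}
\begin{proposition}\label{key}
Let $[t_0,t_0+\theta]$ be a plateau at level $a\le\Omega(0)$, with $t_0\ge2$. Let $w=1$, or let $w$ be as in Lemma \ref{energy}. There is $C_*$ such that, if
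\begin{equation}\label{long}
\theta\ge C_*t_0w^{1/120},
\end{equation}
then $E_{e^{-\omega}g_0}(h)\le e^{-c\theta/h}$ for some $h$ with $ca\le h\le\min\{1,Cw\}$.
\end{proposition}
\begin{proof}
The constants $c,C$ below do not depend on $C_*$, which is taken as large as needed.

\emph{Step 1: there are no close pairs.} Put $\tau=\theta/a$, so that $\tau\ge cC_*t_0a^{-1/2}$. By \eqref{plat}, we can fix $c_1>0$ so that $\varepsilon=e^{-c_1\tau}$ satisfies $V\le\varepsilon^{12}$ on the first half $J$ of the plateau. The number $\varepsilon$ is smaller than any fixed power of $a$, $1/\tau$ and $e^{-t_0}$.

Since $\Omega\le a$, \eqref{Om} gives $g_t([0,3a/2])\ge1/4$. Hence $g_t([0.8a,1.2a])\ge1/5$ on $J$. Integrating \eqref{V1}, we obtain
\begin{equation}\label{P}
\int_JP\,dt\le\varepsilon^{11},\qquad P(t)=\iint_{\substack{y,z\in[H-1,9H]\\|y-z|\le a/4}}(y-z)^2dg_t\,dg_t .
\end{equation}

\emph{Step 2: a time window with bounded losses.} Let $F(t)=\int_{3a/2<y<1/4}y^{-1/2}dg_t$. On $J$, the pairs $x\le y\le3a/2$ contribute at most $\varepsilon^{-2}(Ca^2V)^{3/4}\le1$ to $\lambda_\varepsilon$. So $\lambda_\varepsilon\le2+F$.

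Starting at $t_0+w^{1/2}$, define consecutive intervals $W_1,W_2,\dots$ by $\int_{W_i}(F+1/w)\,dt=1$. Their lengths lie in $[ca,w]$. Let $i$ be the first index with $|W_{i+1}|\ge|W_i|/2$. Put $W^-=W_i$, $W=W_{i+1}$ and $\sigma=|W|$. These intervals end before $t_0+w^{1/2}+3w$, so they lie in $J$, and $\int_{W^-\cup W}\lambda_\varepsilon\,dt\le6$. Choose $t_1$ in the first half of $W$ with $P(t_1)\le\varepsilon^{10}$. Note that $t_1\le3t_0$.

Divide each $K_k\subset I$ into equal \emph{cells} of length between $a/8$ and $a/4$. There are at most $N=\lceil56H/a\rceil$ cells. We claim that
\begin{equation}\label{short}
g_{t_1}(I\setminus A)\ge e^{-Ct_0}\quad\text{if $\sigma<w/4$ and $A$ is a union of at most $c\sigma^{-1/2}$ cells.}
\end{equation}
Indeed, if $\sigma<w/4$, then $|W^-|<w/2$ and $\int_{W^-}F\,dt\ge1/2$. The part of $\int_{W^-}\Pi_t^\varepsilon\,dt$ which comes from $x\in[0.8a,1.2a]$ and $y>3a/2$ has mass at least $1/10$. If $y-x$ lies in a given interval of length $a/2$, then $y$ lies in one shell $[\rho,2\rho]$ with $\rho\ge3a/2$. By \eqref{shell} and Lemma \ref{diss}, such an interval receives mass at most $C\sigma^{1/2}$. Now \eqref{spread}, used from the start of $W^-$ to $t_1$, gives \eqref{short}.

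\emph{Step 3: many cells are heavy.} Number the cells so that their masses at time $t_1$ satisfy $m_1\ge m_2\ge\cdots$. Call cell $j$ \emph{charged} if $m_j\ge\varepsilon$. Since $P(t_1)\le\varepsilon^{10}$, a charged cell contains a point $p_j$ such that
\begin{equation}\label{center}
\int_{\text{cell }j}(z-p_j)^2dg_{t_1}\le\varepsilon^9 .
\end{equation}
By Chebyshev's inequality and Lemma \ref{low}(a), $g_t(B(p_j,2\varepsilon))\ge cm_j$ for $t\in W$, $t\ge t_1$.

The heaviest cells of $K_2$ and $K_4$ are charged, by Lemma \ref{cells}. Denote their masses by $m',m''$ and their points by $p',p''$. Put $\ell=p''-p'\in(H,3H)$.

If removing any $n\ge0$ cells leaves mass at least $m$ in $I$, then $m_M\ge m/(2M^2)$ for some $M>n$. We apply this remark up to four times:
\begin{itemize}
\item with $n=\lfloor g_{t_1}(K_2)/(2m')\rfloor$ and $m=g_{t_1}(K_2)/2$;
\item in the same way for $K_4$;
\item with $n=\lfloor w^{-1/60}\rfloor$ and Lemma \ref{energy}(i), if $w<1$;
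\item with $n=\lfloor c\sigma^{-1/2}\rfloor$ and \eqref{short}, if $\sigma<w/4$.
\end{itemize}
The largest of the indices obtained, which we call $M$, satisfies
\begin{equation}\label{kappa}
M\ge w^{-1/60},\qquad\kappa:=1+\log\frac1{m_M\,m'm''\sigma}\le Ct_0\log^2(2M).
\end{equation}
By \eqref{long},
\begin{equation}\label{kappa2}
\kappa\le Ct_0M^{1/2}\le C\theta M/C_* .
\end{equation}
Since $M\le N\le C/a$, it follows that cell $M$ is charged.

\emph{Step 4: a norm with a gap.} To each charged cell associate the point $\xi_j=(p_j-p')/\ell$ of $\R/\Z$, with \emph{cost} $\kappa+\log(1/m_j)$. Let $\|\xi\|$ be the least total cost of a representation of $\xi$ as a finite sum of terms $\pm\xi_j$. The empty sum has cost $0$, and $\|\xi\|=\infty$ if there is no representation. Let $|\xi|$ be the distance from $\xi$ to $0$. We claim that, for some $c_2>0$,
\begin{equation}\label{gap}
\|\xi\|\le c_2\tau\quad\Longrightarrow\quad|\xi|\le\varepsilon^{1/2}\ \text{ or }\ |\xi|\ge1/N .
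\end{equation}

Take a nonempty representation of cost at most $c_2\tau$. The point associated with $p'$ is $0$ and costs at most $2\kappa$. Adding copies of it, we may assume that there are $2^k\le2c_2\tau$ terms, with total cost at most $3c_2\tau$. We represent a partial sum $\xi'$ by a point of $[p',p'']$ congruent to $p'+\ell\xi'$ modulo $\ell$.

A single term is reached from $p_j$ by at most five operations of the form $p\mapsto p\pm(p''-p')$ or $p\mapsto p'+p''-p$, all within $I$. If $q_1,q_2$ represent two blocks of terms, their sum is represented by $q_1+q_2-p'$ or by $q_1+q_2-p''$. Grouping the terms in pairs, we reach a point $q$ representing $\xi$ in $k+5$ generations.

Starting at $t_1$, allot the time $2^{-i-2}\sigma$ to generation $i\ge1$, and apply Lemma \ref{low}(c) to each operation. Generation $i$ has at most $C2^{k-i}$ operations. Each of them loses a factor at most $e^{C(i+\kappa)}$, including the masses near $p'$ and $p''$. Each $m_j$ enters once for each of its occurrences. The final radius is $2\cdot6^{k+5}\varepsilon\le C\tau^3\varepsilon\le\varepsilon^{1/2}/4$. Hence, throughout the last quarter of $W$,
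\[
g_t(B(q,\varepsilon^{1/2}/4))\ge e^{-Cc_2\tau}\ge\varepsilon,
\]
provided that $c_2$ is small.

If $\varepsilon^{1/2}<|\xi|<1/N$, the distance from $q$ to one of $p',p''$ lies between $\varepsilon^{1/2}$ and $a/8$. Then $P\ge c\varepsilon^3$ on the last quarter of $W$, which contradicts \eqref{P}. This proves \eqref{gap}.

\emph{Step 5: the progression.} Apply Lemma \ref{circle} with $\delta=\varepsilon^{1/2}$ and $\vartheta=c_2\tau/(10N)$. Note that $c\theta\le\vartheta\le C\theta$. Let $n\le N$ be the resulting integer, and let $\Lambda=p'+(\ell/n)\Z$.

Each $\xi_i$ is within $\delta$ of at most $16$ of the points $\xi_{i'}$, because the corresponding $p_{i'}$ lie in at most eight intervals, each meeting at most two cells. So at least $j/16$ of the points $\xi_1,\dots,\xi_j$ are more than $\delta$ apart. By Lemma \ref{circle}(i), for charged $j$,
\[
\kappa+\log(1/m_j)\le\vartheta j/80\quad\Longrightarrow\quad j\le16n .
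\]
By \eqref{kappa2}, $\kappa\le\vartheta M/160$. Taking $j=M$ gives $M\le16n$, and so $\kappa\le\vartheta n/10$. It follows that $m_j\le e^{-\vartheta j/160}$ for charged $j>16n$.

For charged $j\le16n$, either $m_j\le e^{-\vartheta n/4}$ or $\|\xi_j\|\le\vartheta n/2$. In the second case $\dist(p_j,\Lambda)\le2\ell N^2\delta$, by Lemma \ref{circle}(ii). The uncharged cells carry mass at most $N\varepsilon$. Using \eqref{center}, we arrive at
\[
\int_I\dist(\omega,\Lambda)\,dg_{t_1}\le C\varepsilon^{1/4}+C(n+\vartheta^{-1})e^{-\vartheta n/10}.
\]
Since $w^{-1/60}\le M\le16n$, \eqref{long} gives $\theta n\ge cC_*t_0n^{1/2}$. Also $\tau\ge c\theta n$. Therefore
\[
\int_I\dist(\omega,\Lambda)\,dg_{t_1}\le e^{-c\theta n}.
\]
If $w<1$, Lemma \ref{energy}(ii) now forces $\ell/n<1000w$, because $\log^2w\le Cn^{1/2}$. In all cases $ca\le\ell/n\le Cw$. Refine $\Lambda$ to the step $h=\ell/(n\lceil3H\rceil)\le1$, and apply Lemma \ref{back} with $t=t_1$ and $Y=c\theta n$.
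\end{proof}

\begin{proof}[Proof of Theorem \ref{suff}]
Suppose that $g$ does not condense. Let $a_j=0.95^j\,\Omega(2)$, and let $T_j$ be the first time $t\ge2$ with $\Omega(t)\le a_j$. Since $\Omega>0$, it suffices to show that the $T_j$ are finite and bounded.

By Lemma \ref{bad}, the bounded intervals $[T_j,T_{j+1}]$ which are not plateaus at level $a_j$ have finite total length. Also, if $T_j<\infty=T_{j+1}$, then $[T_j,T_j+\theta]$ is a plateau for all large $\theta$.

Assume the second hypothesis. On a plateau, \eqref{mono} and \eqref{plat} give
\[
g_0([0,a/4])\le2g_{t_0}([0,a/2])\le Ce^{-c\theta/a}.
\]
So the $T_j$ are finite, and the plateaus have total length at most $C\sum_ja_j\log(C/g_0([0,a_j/4]))<\infty$.

Assume now the first hypothesis, and write $E=E_{e^{-\omega}g_0}$. If $T_j<\infty=T_{j+1}$, Proposition \ref{key} with $w=1$ and $\theta\to\infty$ gives $E(ca_j)=0$, which is impossible. So all $T_j$ are finite.

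Let $j_1<j_2<\cdots$ be the indices of the plateaus; if there are finitely many, we are done. For large $k$, choose a good time $t_-$ in the plateau of index $j_{k-100}$, and put $w=\Omega(t_-)$. Then $32a_{j_k}\le w\le w_0$. By Proposition \ref{key},
\[
T_{j_k+1}-T_{j_k}\le C_*T_{j_k}\,a_{j_{k-100}}^{1/120}+Ch_k\log\frac1{E(h_k)}
\]
for some $h_k\le1$ with $ca_{j_k}\le h_k\le Ca_{j_{k-100}}$. Each dyadic interval contains a bounded number of the $h_k$. As $E$ is monotone,
\[
\sum_kh_k\log\frac1{E(h_k)}\le C\int_0^1\log\frac1{E(r)}\,dr<\infty .
\]
Thus $T_{j+1}\le(1+\alpha_j)T_j+\gamma_j$ for two summable sequences $\alpha_j,\gamma_j\ge0$, and the $T_j$ are bounded.
\end{proof}

\section{Solutions without condensation: pulsating behavior}

\subsection{A necessary condition for condensation}
\begin{theorem}\label{nec}
If some weak solution with datum $g_0$ condenses, then
\[
\int_0^1\log E^+_{g_0}(r)\,dr>-\infty .
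\]
\end{theorem}
\begin{proof}
Let $g_T(\{0\})=r_0^2>0$ and $0<r<r_0$. Take $\Lambda=b+h\Z$ with $h\ge b\ge r$, and put $d=\min\{1,\dist(\cdot,\Lambda)/r\}$. Then $d(\omega_4)\le d(\omega_1)+d(\omega_2)+d(\omega_3)$. Since $\Lambda$ does not meet $(0,r)$, we have $d(\omega)\ge\omega/r$ on $[0,r/2]$.

Choose a smooth $\psi$ with $cd^2\le\psi\le Cd^2$ and $|\psi''|\le Cr^{-2}$. Choose a smooth nonincreasing $\zeta$, equal to $1$ on $[0,r/4]$ and to $0$ on $[r/2,\infty)$, with $|\zeta''|\le Cr^{-2}$. Set
\[
U=\av\psi_t,\qquad m=\av\zeta_t,\qquad F=\av{\max\{\omega,r/4\}^{-1/2}}_t .
\]
Let $T_r\le T$ be the first time with $m\ge r^2$. We estimate $U'$ and $m'$ for $t<T_r$.

\emph{Triples with $y\ge r/4$.} Here $G_\psi\le C(yz)^{-1/2}(\psi(x)+\psi(y)+\psi(z))$, which contributes at most $CF^2U$ to $U'$. Since $\zeta$ is nonincreasing, $3\sqrt{yz}\,G_\zeta\le3\zeta(x)+\beta\zeta(x+y-z)$. The last term is at most $\zeta(x)$ if $x\le r/4$, and at most $2d(x+y-z)^{1/2}$ otherwise. The contribution to $m'$ is therefore at most $CF^2(m+U^{1/4})$.

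\emph{Triples with $y<r/4$.} By \eqref{Gb}, $G_\zeta\le C/r$, which contributes at most $Cm^2/r\le Cm$ to $m'$. Also $G_\psi\le Cr^{-1/2}d(y)^{3/2}z^{-1/2}$, and $G_\psi\le Cd(y)/r$. We use the first bound for $z\ge r/4$ and the second for $z<r/4$. By H\"older's inequality and $m\le r^2$, the contribution to $U'$ is at most
\[
Cr^{-1/2}m^{5/4}U^{3/4}F+Cr^{-1}m^{5/2}U^{1/2}\le CmU^{3/4}F+Cm^2U^{1/2}.
\]

Hence $Y=U+m^4$ satisfies $Y'\le C(1+F^2)Y$ on $[0,T_r)$. On this interval $F\le2+F_r$, where $F_r(t)=\int_{\omega>r/4}\omega^{-1/2}dg_t$. Moreover $Y(T_r)\ge r^8$, and
\[
Y(0)\le Cr^{-1}\int\min\{1,\dist(\omega,b+h\N_0)\}\,dg_0 .
\]
Taking the infimum over $b$ and $h$, we obtain
\[
\log\frac1{E^+_{g_0}(r)}\le C+9\log\frac1r+C\int_0^T(1+F_r(t)^2)\,dt .
\]
For every $t$,
\[
\int_0^\infty F_r(t)^2dr=\iint_{x,y>0}\frac{4\min\{x,y\}}{\sqrt{xy}}\,dg_t\,dg_t\le4 .
\]
So $\log(1/E^+_{g_0})$ is integrable on $(0,r_0)$, and by monotonicity on $(0,1)$.
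\end{proof}

\begin{remark}
Theorems \ref{suff} and \ref{nec} also hold for the mass conserving solutions with non interacting condensate of \cite{EV}, for which the triple integral is taken over $(0,\infty)^3$. The two notions agree when there is no condensate, and the last proof only uses nonnegative upper bounds for $G_\psi$ and $G_\zeta$.
\end{remark}

\subsection{Pulsating behavior}
By Lemma \ref{bad}, a solution which does not condense is close to a Dirac mass outside a set of times of finite measure. The next result shows that this Dirac mass breaks up infinitely often. It settles the question on pulsating solutions in the list of open problems of \cite{EV}.

\begin{theorem}\label{puls}
There is an absolute constant $\sigma>0$ with the following property. If a weak solution of mass one does not condense and $g_t\rightharpoonup\delta_0$, then
\[
\liminf_{t\to\infty}\ \sup_{p>0}\ g_t(B(p,\sigma p))\le1-\sigma .
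\]
\end{theorem}
\begin{proof}
We have $\Omega(t)\to0$. By \eqref{Om}, a time at which the supremum exceeds $1-\sigma$ is good, if $\sigma\le c\eta$. So it suffices to show that, for small $\eta$, every interval $[t_1,t_2]$ with $\Omega(t_2)=0.95\,\Omega(t_1)$ contains a bad time. Suppose not, and scale so that $a=\Omega(t_1)=1$.

Let $0\le\zeta\le1$ be smooth, supported in $[0.97,1.03]$, and equal to $1$ on $[0.99,1.01]$. With $\psi$ and $\Sigma$ as in Lemma \ref{inst}, we claim that
\begin{equation}\label{Gz}
G_\zeta\ge-C\Sigma-C\mathbf 1_{\{y\ge1/4\}}(yz)^{-1/2}\beta\psi(x+y-z).
\end{equation}
If $y<1/4$, this holds because $\Sigma\ge c$. If $y\ge1/4$ and $z\le3/2$, it follows from \eqref{Gb} and $(z-x)^2\le2\Sigma$. Let $z>3/2$ and $u=z-y$. Negative terms occur only if $\beta>0$ and $x\le1.03$. In that case
\[
3\sqrt{yz}\,G_\zeta\ge\beta[\zeta(x+u)+\zeta(x-u)-2\zeta(x)]-\beta\zeta(y)\ge-C\beta u^2,
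\]
because $\zeta(y)\ne0$ implies $u\ge0.47$. Since $u^2\le2\psi(x)+2\psi(x-u)$, we get \eqref{Gz}.

By \eqref{Gz}, \eqref{Gpsi} and Lemma \ref{inst}, $\frac d{dt}\av\zeta_t\ge-C(V'+CV)\ge-CV'$ a.e.\ on $[t_1,t_2]$. But $\av\zeta_{t_1}\ge1-\eta$ and $\av\zeta_{t_2}\le\eta$. Hence $1-2\eta\le CV(t_2)\le C\eta$, which is false for small $\eta$.
\end{proof}

\section{The criterion, examples and open problems}

\subsection{The criterion}
Let $g_0^s$ denote the translate of $g_0$ by $s\ge0$.

\begin{theorem}\label{main}
Let $g_0\neq0$ satisfy $\int e^{\lambda\omega}dg_0<\infty$ for some $\lambda>0$.

(i) If $g_0$ is a Brjuno measure, then for every $s\ge0$ every weak solution with datum $g_0^s$ condenses.

(ii) If $g_0$ is not a Brjuno measure, then for almost every $s>0$ no weak solution with datum $g_0^s$ condenses.

(iii) Suppose that $g_0$ has atoms at two positive points with rational ratio, and that $g_0([0,r])\le Cr^\gamma$ for some $\gamma>0$. Then a weak solution with datum $g_0$ condenses if and only if $g_0$ is a Brjuno measure.
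\end{theorem}
\begin{proof}
We take the mass to be one. Part (i) follows from Theorem \ref{suff} and the remarks after \eqref{B}. For the other parts we use that, if $\omega\ge\sigma$ and $0<\sigma\le1$,
\begin{equation}\label{pos}
\min\{1,\dist(\omega,\Lambda\cap(0,\infty))\}\le\sigma^{-1}\min\{1,\dist(\omega,\Lambda)\}.
\end{equation}

(ii) There are finite numbers $L_j\ge0$ with $\sum2^{-j}L_j=\infty$, and progressions $\Lambda_j$ of step at least $2^{-j}$, such that $\int\min\{1,\dist(\omega,\Lambda_j)\}\,dg_0\le2e^{-L_j}$. Given $K>1$, let $S$ be the set of $s\in[1/K,K]$ with $\int_0^1\log(1/E^+_{g_0^s})\,dr\le K$. It is closed, because $E^+_g(r)$ is upper semicontinuous in $g$. By Theorem \ref{nec} it suffices to show that $|S|=0$.

Suppose that $|S|>0$, and put $\sigma=|S|/(2K+4)$. The set of $s\in[1/K,K]$ for which $\Lambda_j+s$ meets $(0,\sigma2^{-j})$ has measure at most $(K+2)\sigma=|S|/2$. For the remaining $s$, \eqref{pos} gives $E^+_{g_0^s}(r)\le2Ke^{-L_j}$ for $r\le\sigma2^{-j}$. Integrating over $s\in S$ and $\sigma2^{-j-1}<r\le\sigma2^{-j}$, we get
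\[
K|S|\ge\frac{|S|}2\sum_j\sigma2^{-j-1}(L_j-\log2K)=\infty,
\]
which is a contradiction.

(iii) Let the atoms be at $pu$ and $qu$, with integers $0<p<q$. Suppose that $\int\min\{1,\dist(\omega,b+h\Z)\}\,dg_0\le e$, with $e$ small and $h\ge r$. Both atoms are within $Ce$ of $b+h\Z$, so $(q-p)b$ is within $Ce$ of $h\Z$. After moving $b$ by at most $Ce$, the first positive point of the progression is at least $r/(q-p)$. Using \eqref{pos} with $\sigma=\sqrt e$, we obtain $E^+_{g_0}(r/(q-p))\le CE_{g_0}(r)^c$. The result follows from (i) and Theorem \ref{nec}.
\end{proof}

\subsection{Examples}
An irrational $\alpha$, with continued fraction denominators $q_n$, is a \emph{Brjuno number} if $\sum q_n^{-1}\log q_{n+1}<\infty$.

\begin{corollary}\label{cor}
(a) If a finite measure $g_0$ is not carried by a set of logarithmic capacity zero, every weak solution condenses. This includes all data with a nonzero absolutely continuous part.

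(b) Let $0<\alpha<1$, and let $g_0$ consist of three atoms at $1$, $1+\alpha$ and $2$, with arbitrary positive masses. A weak solution condenses if and only if $\alpha$ is a Brjuno number.

(c) Let $g_0=\sum_{n\ge0}\varepsilon_n\delta_{2^{-n}}$ have mass one. A weak solution condenses if and only if $\sum_n2^{-n}\log\big(\sum_{k\ge n}\varepsilon_k\big)>-\infty$.

(d) In the space of probability measures on $[1,2]$ with the narrow topology, there is a dense $G_\delta$ set of nonatomic data with full support for which no weak solution condenses.
\end{corollary}
\begin{proof}
(a) The logarithmic potential of a compactly supported finite measure is infinite only on a set of capacity zero \cite[Theorem 3.5.1]{Ra}. Restricting $g_0$ to a bounded set on which such a potential is bounded, we find a compactly supported probability measure $\mu\le Ce^{-\omega}g_0$ with $\iint\log^+(1/|x-y|)\,d\mu\,d\mu<\infty$. Let $Q(u)=\mu\otimes\mu(\{|x-y|\le u\})$, so that $\int_0^1Q(u)\,du/u<\infty$.

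If $E_\mu(r)<u/4$ with $u,r<1$, half of the mass of $\mu$ lies in at most $C/r$ intervals of length $u$. By the Cauchy--Schwarz inequality, $Q(u)\ge cr$. Hence $|\{r<1:4E_\mu(r)<u\}|\le CQ(u)$. Integrating against $du/u$ shows that $\mu$ is a Brjuno measure, and Theorem \ref{suff} applies.

(b) Let $\Delta(R)=\min_{1\le q\le R}\dist(q\alpha,\Z)$. The progressions $q^{-1}\Z$ show that $E_{g_0}(r)\le C\Delta(1/r)$. Conversely, let the three atoms be within $e<1/4$ of a progression of step $h\ge r$. Then $|1-qh|\le2e$ and $|\alpha-ph|\le2e$ for some integers $p$ and $1\le q\le2/r$, whence $h|q\alpha-p|\le4e$. So $E_{g_0}(r)\ge cr\Delta(2/r)$.

Thus \eqref{B} is equivalent to $\int_1^\infty R^{-2}\log\Delta(R)\,dR>-\infty$. This fails for rational $\alpha$. For irrational $\alpha$, $\Delta(R)$ is comparable to $1/q_{n+1}$ on $[q_n,q_{n+1})$, and $\sum q_n^{-1}\log q_n$ always converges. So \eqref{B} holds exactly for Brjuno numbers. Apply Theorem \ref{main}(iii).

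(c) We have $E^+_{g_0}(2^{-n})\le\sum_{k>n}\varepsilon_k=g_0([0,2^{-n-1}])$. Apply Theorems \ref{suff} and \ref{nec}.

(d) By Fatou's lemma, $g\mapsto\int_0^1\log(1/E_g^+)\,dr$ is lower semicontinuous. It is infinite on the dense set of measures carried by some $n^{-1}\Z$, hence on a dense $G_\delta$ set. The nonatomic measures with full support also form a dense $G_\delta$ set. Apply Theorem \ref{nec}.
\end{proof}

\begin{remark}\label{exc}
Condition \eqref{B} is not necessary for every individual datum. Let $x_k=\sum_{i>k}1/i!$ and $g_0=\sum_{k\ge2}e^{-(k-2)!}\delta_{x_k}$. The points $x_2,\dots,x_k$ lie in a progression of step $1/k!$, so $E_{g_0}(1/k!)\le Ce^{-(k-1)!}$. Since $\sum1/k=\infty$, \eqref{B} fails. However,
\[
-\int_0^1\log g_0([0,r])\,dr\le C+\sum_kx_k(k-1)!<\infty .
\]
So $g_0$ condenses by Theorem \ref{suff}. Translating $g_0$ slightly does not change $E_{g_0}$, but for almost every translation it destroys condensation.
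\end{remark}

\subsection{Open problems}
Our results do not give a necessary and sufficient condition for every single datum. Two cases remain.
\begin{itemize}
\item The exceptional null set of translates in Theorem \ref{main}(ii) is not characterized. It corresponds to approximating progressions whose first positive point is much smaller than their step. We do not claim that the condition of Theorem \ref{nec} is sufficient there.
\item Without an exponential moment, Theorem \ref{suff} involves $e^{-\omega}g_0$, whereas Theorem \ref{nec} involves $g_0$. We have not determined the exact effect of heavy tails.
\end{itemize}

\section{An auxiliary result}

For $\xi\in\R/\Z$, let $|\xi|$ be the distance from $\xi$ to $0$.

\begin{lemma}\label{circle}
Let $\|\cdot\|:\R/\Z\to[0,\infty]$ be even and subadditive, with $\|0\|=0$. Let $N\ge1$ be an integer, $\vartheta>0$ and $0<\delta\le1/(100N^3)$. Suppose that
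\begin{equation}\label{gap2}
\|\xi\|\le10\vartheta N\quad\Longrightarrow\quad|\xi|\le\delta\ \text{ or }\ |\xi|\ge1/N .
\end{equation}
Then there is an integer $1\le n\le N$ with the following properties.

(i) If $M\le N$ points of norm at most $\vartheta M/5$ are more than $\delta$ apart, then $M\le n$.

(ii) Every $\xi$ with $\|\xi\|\le\vartheta n/2$ is within $2N^2\delta$ of $n^{-1}\Z$.
\end{lemma}
\begin{proof}
On $\{\|\xi\|\le5\vartheta N\}$, the relation $|\xi-\xi'|\le\delta$ is an equivalence relation, by \eqref{gap2}. Inequivalent points are at least $1/N$ apart, so there are at most $N$ classes.

Call an integer $1\le n\le2N$ \emph{admissible} if there are $n$ inequivalent points of norm at most $\vartheta n$, each within $n^2\delta$ of $n^{-1}\Z$. In that case $n\le N$, and exactly one of these points is near each element of $n^{-1}\Z/\Z$. The integer $1$ is admissible. Let $n$ be the largest admissible integer, and let $S$ be a corresponding set of points.

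(i) Let $A=\{\|\xi\|\le\vartheta M/5\}$. For $0\le j\le25N/M$, let $n_j$ be the number of classes which meet the $j$-fold sum $jA$. Then $n_1\ge M$.

Suppose that $j\ge1$ and $n_{j+1}>n_j$. Choose $\xi\in(j+1)A$ not equivalent to any point of $jA$. The set $\xi+A$ meets at least $M$ classes, none of which meets $(j-1)A$. Hence $n_{j+2}\ge n_{j-1}+M$. Since $n_j\le N$, there is a first $k\ge1$ with $n_{k+1}=n_k=:n'$. Using $j=2,5,8,\dots$, we find $n'\ge(\lfloor k/3\rfloor+1)M\ge kM/3$. Also $k\le n'$, because $n_1<\dots<n_k$.

Choose representatives of these $n'$ classes in $kA$. Their norms are at most $k\vartheta M/5\le\vartheta n'$. Translation by any $\alpha\in A$ permutes the representatives, up to errors at most $\delta$. Summing over them gives $|n'\alpha|\le n'\delta$, so $\alpha$ is within $\delta$ of $\Z/n'$. Each representative is therefore within $k\delta$ of $\Z/n'$. Thus $n'$ is admissible, and $M\le n'\le n$.

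(ii) Let $q\ge1$ be the least integer with $\dist(q\xi,n^{-1}\Z)<1/(2N)$. By Dirichlet's theorem, $q\le2N/n$. There is $z\in S$ with $|q\xi-z|<1/N$, and $\|q\xi-z\|\le2\vartheta N$. By \eqref{gap2}, $|q\xi-z|\le\delta$. Hence $|\xi-j/(nq)|\le2n^2\delta/q$ for some integer $j$. The minimality of $q$ implies that $j$ and $q$ are coprime.

Consider the $nq$ points $z+i\xi$, with $z\in S$ and $0\le i<q$. They are within $3n^2\delta$ of distinct elements of $(nq)^{-1}\Z/\Z$, so they are more than $\delta$ apart. Their norms are at most $\vartheta n+(q-1)\vartheta n/2\le\vartheta nq$. If $q\ge2$, then $nq$ is admissible, which contradicts the choice of $n$. So $q=1$, and (ii) follows.
\end{proof}

\end{document}
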